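# Base Points and Separation of Points for Cusp Forms of Small Weight

Claude

*Autonomous unpublished manuscript*

**Abstract**

In this paper we study how large the weight must be for cusp forms to give an injective morphism on a locally symmetric variety.

In the first part we prove two criteria for adjoint linear systems. One is a Fujita-type theorem for several line bundles: if $L_1,\dots,L_s$ are nef of numerical dimensions $\nu_1,\dots,\nu_s$ and $L=\sum\nu_jL_j$ is ample, then $K_X+3L$ is globally generated and $K_X+6L$ separates points.

In the second part we consider smooth compact, or neat arithmetic, quotients of a bounded symmetric domain of dimension $n$. We show that their $r$-dimensional subvarieties have canonical degree at least $r!/2^r$. We deduce that cusp forms of canonical weight $m\ge 15\log n+31$ have no common zero and separate all points. For Hilbert modular varieties, ball quotients and orthogonal modular varieties, $m\geq12$ suffices in every dimension and at every such level.

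# INTRODUCTION

Quotients of bounded symmetric domains, like abelian varieties, are mapped to projective space by automorphic forms. For abelian varieties Lefschetz's theorem says that theta functions of level three always suffice. For a quotient $\Gamma\backslash\mathcal D$ the classical theory ([3]) only provides a sufficiently large weight, and it is natural to ask whether this weight really has to grow with $n=\dim\mathcal D$. We normalize weights so that forms of weight $m$ are $m$-canonical forms. We address three related problems:

- we bound the weight needed to remove all base points and to separate all points;
- we bound from below the degrees of the subvarieties of $\Gamma\backslash\mathcal D$, uniformly in $\Gamma$;
- we prove criteria for adjoint bundles that can exploit such bounds, or the presence of many nef classes.

Earlier results are of two kinds. Hwang–To ([9]), Yeung ([20]) and Memariansorkhabi ([13]) obtain small weights, and even embeddings. They assume that the injectivity radius or the systole is large, or that $\Gamma$ lies deep in a tower of coverings.

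For arbitrary $\Gamma$ one relies on general theorems about adjoint bundles. The theorem of Angehrn–Siu ([1]) gives a weight quadratic in $n$; see Di Cerbo–Di Cerbo ([5]) for non-compact ball quotients. Recently Han ([8]) proved a linear bound for freeness and also treated separation of points. Fujita's freeness conjecture was then proved in [16], and it removes the base points of a compact quotient in weight $n+2$. These linear bounds improve when the canonical class is divisible. They give a bounded weight for compact quotients of an irreducible domain of type IV, and for compact ball quotients whose canonical class is divisible by $n+1$. For the polydisc they give a weight of order $n$, and for the Siegel space one of order $\sqrt n$.

We prove that cusp forms have no common zero and separate points in the following weights (Theorems 3.A and 3.B).

| Domain | Weight |
|---|---|
| polydisc | $m\ge7$ |
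| ball | $m\ge11$ |
| product of discs and domains of type IV | $m\ge12$ |
| irreducible of rank $\rho$ | $m\ge30\log\rho+52$ |
| arbitrary of dimension $n$ | $m\ge15\log n+31$ |

Our main tool is the minimization of an exponential sum over valuations, introduced in [16]. Chapter 1 develops it, with proofs, in the form we need. Chapter 2 adds two ingredients. The minimization can be confined to a given log canonical center, and it can be tested against a nef class of small numerical dimension. In Chapter 3 we bound degrees by means of the Schubert calculus of the compact dual, and we derive the table above.

**Notation:**

We work over $\mathbb C$. Unless otherwise stated $X$ is a smooth projective variety of dimension $n\geq1$, and subvarieties are irreducible. The letter $e$ always denotes the base of natural logarithms. We will often use the inequality $(r!)^{1/r}>(r+1)/e$.

By $\mathrm{Val}_x$ we mean the set of quasi-monomial valuations, including the trivial one, whose closed center contains the point $x$. The log discrepancy with respect to $(X,\Delta)$ is $A_\Delta$. We say that $\Delta$ is klt or lc when $(X,\Delta)$ is. The augmented base locus of $L$ is $\mathbf B_+(L)$.

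# CHAPTER 1. EXPONENTIAL SUMS: BACKGROUND MATERIAL

The following ideas of this Chapter come from [16]: the functional, the use of flags to move the base point, and the comparison of a tangential variation with the Brunn–Minkowski inequality. We need in addition a boundary, log canonicity of the resulting divisor, and a second polarization unrelated to the first.

## 1.1 Singularities of Pairs

Let $\Delta$ be an effective $\mathbb Q$-divisor on $X$. We will use the following facts.

**(a) Summation formula** ([15], [11]). For ideals $\mathfrak a_i$ and $c>0$,
$$\mathcal J\big(\Delta;(\textstyle\sum\mathfrak a_i)^c\big)=\sum_{\sum\lambda_i=c}\mathcal J\big(\Delta;\prod\mathfrak a_i^{\lambda_i}\big).$$

**(b) Semicontinuity** ([12, §9.5.D]). For an algebraic family of ideals $\mathfrak a_t$ on $X$, the set of $(z,t)$ such that $(X,\Delta+c\,\mathfrak a_t)$ is not klt at $z$ is closed.

**(c) Retraction** ([10]). On a log resolution every valuation retracts to a monomial one with the same values on the components of the simple normal crossing divisor. The center can only grow. The log discrepancy drops, unless the valuation was already monomial.

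**(d) Izumi's inequality.** If $\Delta$ is klt at $x$, there is a constant $C$ such that $v(f)\le C A_\Delta(v)\operatorname{mult}_xf$ for all $v\in\mathrm{Val}_x$ and $0\neq f\in\mathcal O_{X,x}$. This follows from $\operatorname{lct}_x(f)\ge1/\operatorname{mult}_xf$, because $(1+\theta)\Delta$ is lc at $x$ for some $\theta>0$.

We also need an elementary bound on Hilbert functions.

**Lemma 1.1.1.** *Let $h$ be the Hilbert function of a non-negatively graded module, with finite dimensional pieces, over a polynomial ring $R$ in $\nu+1\ge2$ variables. Let $a\ge a_0$, and suppose that some system of homogeneous generators has at most $g$ elements in the degrees $a_0+1,\dots,a+1$. Then*
$$h(a+1)\le\Big(1+\frac{\nu}{a-a_0+1}\Big)h(a)+g\binom{a+\nu}{\nu-1}.$$

*Proof.* The generators give a filtration whose quotients are shifts of cyclic modules $R/I$. The Hilbert function $h'$ of $R/I$ satisfies
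$$(j+1)h'(j+1)\le(j+\nu+1)h'(j),\qquad h'(j+1)\le h'(j)+\binom{j+\nu}{\nu-1}.$$
For the first inequality we may assume $I$ monomial. Count the pairs $(u,i)$, with $u$ a monomial of degree $j$ and $x_iu\notin I$, giving each the weight $1+\deg_{x_i}u$. The total equals the left hand side and is at most the right hand side. For the second inequality, reduce modulo one variable.

Now apply the first inequality to the generators of degree at most $a_0$, and the second to the others. □

## 1.2 Minimizing Valuations

**Setting 1.2.1.** We fix a point $x$, an effective $\mathbb Q$-divisor $\Delta$ which is klt at $x$, a very ample line bundle $M$, and a rational number $\kappa>0$. For a valuation $v$ and a line bundle $N$ we put
$$Q_v(N):=\min_{(s_i)}\sum_ie^{-v(s_i)/\kappa}=\int_0^\infty e^{-t}\dim\frac{H^0(N)}{\{s\mid v(s)>\kappa t\}}\,dt.\tag{1.2.1}$$
The minimum runs over the bases of $H^0(N)$. It is attained by the bases *adapted* to the filtration defined by $v$. We set
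$$F(v):=A_\Delta(v)+\log Q_v(M),\qquad \mu(z):=\inf_{v\in\mathrm{Val}_z}F(v).$$
Since $M$ is globally generated, $Q_v(M)\ge1$.

*Remark* 1.2.2. Let $\mathfrak b_i$ be nonzero ideals and let $u_i\ge0$ be rational numbers, not all zero. Choose $b>0$ such that $b/u_i$ is an integer whenever $u_i>0$, and put $\mathfrak a=\sum_{u_i>0}\mathfrak b_i^{b/u_i}$. If $c>0$ and $\Delta$ is klt at $z$, the following are equivalent:

(i) some $v\in\mathrm{Val}_z$ satisfies $A_\Delta(v)\le c$ and $v(\mathfrak b_i)\ge u_i$ for all $i$;

(ii) the pair $(X,\Delta+\frac cb\mathfrak a)$ is not klt at $z$.

Indeed the conditions $v(\mathfrak b_i)\ge u_i$ amount to $v(\mathfrak a)\ge b$, and a non-klt place can be rescaled so that $v(\mathfrak a)=b$.

**Lemma 1.2.3.** *If $W$ is a subvariety through $x$, then $\mu(z)\ge\mu(x)$ for very general $z\in W$.*

*Proof.* Consider rational data $c>0$ and $u_1\ge u_2\ge\dots\ge0$ with
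$$c+\log\sum e^{-u_i/\kappa}<\mu(x).$$
The $u_i$ are not all zero, because $\mu(x)\le\log h^0(M)$. For a complete flag $V_\bullet$ of $H^0(M)$, let $\mathfrak b_i$ be the base ideal of $V_i$. By (b) and the properness of the flag variety, the points $z$ at which (ii) holds for some flag form a closed set. This set misses $x$, since (i) at $x$ would give $F(v)<\mu(x)$.

Every $z$ at which $\Delta$ is klt and $\mu(z)<\mu(x)$ belongs to one of these countably many closed sets. □

The next proof uses the summation formula to add two valuations, as Xu and Zhuang do in [19].

**Proposition 1.2.4.** *The function $F$ attains its minimum on $\mathrm{Val}_x$. Let $v$ be a minimizer, with center $W$, and let $(s_i)$ be a basis of $H^0(M)$ adapted to $v$. Put*
$$p_i=\frac{e^{-v(s_i)/\kappa}}{Q_v(M)},\qquad D=\frac1\kappa\sum p_i\operatorname{div}(s_i).$$
*Then $\Delta+D$ is lc at $x$, and $W$ is either $X$ or an lc center of $\Delta+D$. The same holds for some effective $\mathbb Q$-divisor $D'\equiv M/\kappa$ in place of $D$.*

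*Proof.* Fix a basis and consider the function $A_\Delta(v)+\log\sum e^{-v(s_i)/\kappa}$. By (c), it suffices to minimize it over the valuations in $\mathrm{Val}_x$ which are monomial on a log resolution of $\Delta+\sum\operatorname{div}(s_i)$. These form finitely many closed cones. On each cone the function is continuous and at least $A_\Delta$, hence proper. So the minimum is attained.

This minimum depends only on the discrepancies, the orders of the $s_i$, and the list of strata whose image contains $x$. By generic resolution and noetherian induction on the variety of bases, the resolutions can be chosen so that only finitely many such data occur. Thus $F$ has a minimizer $v$.

*Claim:* For every $w\in\mathrm{Val}_x$,
$$\mu(x)\le A_\Delta(v)+A_\Delta(w)+\log\sum e^{-(v(s_i)+w(s_i))/\kappa}.$$

Take rational numbers $0\le u_i\le v(s_i)+w(s_i)$ and $c>A_\Delta(v)+A_\Delta(w)$. It is enough to show that $\mu(x)\le c+\log\sum e^{-u_i/\kappa}$. If all the $u_i$ vanish we use the trivial valuation.

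Otherwise we use Remark 1.2.2, with $\mathfrak b_i$ the ideal of $\operatorname{div}(s_i)$. If $\lambda_i\geq0$ and $\sum\lambda_i=c/b$, the divisor $\Theta=\sum_{u_i>0}\lambda_i(b/u_i)\operatorname{div}(s_i)$ satisfies $v(\Theta)+w(\Theta)\ge c$. Hence $\Delta+\Theta$ is not lc at $x$. By (a), condition (ii) holds at $x$, and (i) gives the Claim.

We apply the Claim to $\varepsilon w$. Equality holds at $\varepsilon=0$, and differentiating gives $w(D)\le A_\Delta(w)$. So $\Delta+D$ is lc at $x$. Differentiating $F(tv)$ at $t=1$ gives $v(D)=A_\Delta(v)$. By (c), if $v$ is non-trivial it is monomial along components of log discrepancy zero, and $W$ is an lc center.

These properties are expressed by finitely many rational linear equations and inequalities in the $p_i$. So they also hold for some rational probability vector, which defines $D'$. □

## 1.3 Positive Dimensional Centers

A minimizer whose center is not a point forces $Q_v$ to grow quickly.

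**Proposition 1.3.1.** *Let $v$ be a minimizer whose center $W$ has dimension $r>0$. Let $G$ be very ample, and let $\delta$ and $l$ be integers with $1\le\delta\le G^r\cdot W$ and $l\ge r+\delta$. Then*
$$\frac{Q_v(M+lG)}{Q_v(M)}\ge1+\frac r{r+1}\cdot\frac{\delta^{1/r}(l-r-\delta)}{\kappa+1/2}.$$

*Proof.* We split the proof in three steps.

**Step 1:** *Initial exponents.* On a log resolution of $\Delta$, the valuation $v$ is monomial with positive weights $\alpha$ along a stratum $\Sigma$ dominating $W$. If $v$ is trivial, $\Sigma$ is the whole resolution. Take a very general point of $\Sigma$ and call $z$ its image. By Lemma 1.2.3, $\mu(z)\ge\mu(x)$.

Choose sections $\ell_0,\dots,\ell_r$ of $G$ such that the functions $y_i=\ell_i/\ell_0$ are coordinates on $W$ centered at $z$. At the chosen point of $\Sigma$ we use coordinates $(\xi,y,t)$, where $\xi$ are the equations of the components defining $\Sigma$.

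Order the monomials $\xi^\beta y^\gamma t^\zeta$ first by $\alpha\cdot\beta$, then by $|\gamma|$, then by total degree, then lexicographically. The initial exponent of a section is that of its least monomial, computed in a local frame at $z$. Initial exponents are additive, and a basis with distinct initial exponents is adapted to $v$.

Let $(s_i)$ be such a basis of $H^0(M)$. We denote by $\mathbb E$ the average with respect to the weights $p_i$. Fixing $(\beta,\zeta)$ cuts the set of initial exponents into slices $S\subset\mathbb N^r$, and $p_i$ is constant on each slice. Inside $\mathbb E$, the symbol $S$ denotes the slice containing the $i$-th exponent.

**Step 2:** *The slices are small.* Give $\xi$, $y$, $t$ the weights $\alpha$, $\varepsilon$, $0$. This defines $v_\varepsilon\in\mathrm{Val}_z$ with $A_\Delta(v_\varepsilon)=A_\Delta(v)+r\varepsilon$. For small $\varepsilon$ we have $v_\varepsilon(s_i)=v(s_i)+\varepsilon|\gamma_i|$. Since $F(v_\varepsilon)\ge\mu(z)\ge F(v)$, differentiating gives $\mathbb E|\gamma|\le r\kappa$.

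Among the subsets of $\mathbb R_{\ge0}^r$ of given volume, a standard simplex minimizes the mean of the sum of the coordinates. Applying this to $S+[0,1]^r$, the mean of $|\gamma|$ on $S$ is at least $\frac r{r+1}(r!|S|)^{1/r}-\frac r2$. Therefore
$$\mathbb E\big[(r!|S|)^{1/r}\big]\le(r+1)(\kappa+1/2).\tag{1.3.1}$$

**Step 3:** *Small slices grow quickly.* A section which does not vanish identically on $W$ restricts on $\Sigma$ to a series in $y$ alone. So its initial exponent has the form $(0,\gamma,0)$. Let $T$ be the set of such $\gamma$ for the bundle $(l-r)G$. Then $|T|$ is the rank of the restriction map to $W$.

A general projection maps $W$ birationally onto a hypersurface of degree $G^r\cdot W$ in $\mathbb P^{r+1}$, a linear $W$ being regarded as a hyperplane. Hence
$$|T|\ge\sum_{i=0}^{\delta-1}\binom{l-i}{r}\ge\frac{\delta\,(l-r-\delta)^r}{r!}.\tag{1.3.2}$$

Products of $r$ of the sections $\ell_i$ realize every $\gamma\in\{0,1\}^r$. So the slice of $M+lG$ with the same $(\beta,\zeta)$ as $S$ contains $S+T+\{0,1\}^r$. As in [7], the Brunn–Minkowski inequality for $S+[0,1]^r$ and $T+[0,1]^r$ gives
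$$|S+T+\{0,1\}^r|\ge\big(|S|^{1/r}+|T|^{1/r}\big)^r\ge|S|\Big(1+r\,(|T|/|S|)^{1/r}\Big).$$
Summing over the slices, the ratio in the statement is at least $1+r\,\mathbb E[(|T|/|S|)^{1/r}]$. We conclude by Jensen's inequality, (1.3.1) and (1.3.2). □

# CHAPTER 2. ADJOINT LINEAR SYSTEMS

On a product of projective spaces, the twist needed to make the canonical bundle free depends on the dimensions of the factors and not on their number. Our first theorem says that, up to a constant, this is a numerical phenomenon.

**Theorem 2.A.** *Let $L_1,\dots,L_s$ be nef line bundles on $X$, and let $\nu_j\ge1$ be an integer not smaller than the numerical dimension of $L_j$. Assume that $L=\sum\nu_jL_j$ is big, and put $U=X\setminus\mathbf B_+(L)$. Let $N\equiv mL$ be a line bundle, with $m\in\mathbb Q$.*

*(a) If $m>e$, then $K_X+N$ is globally generated on $U$.*

*(b) If $m>2e$, then $K_X+N$ also separates the points of $U$.*

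The second theorem is of Angehrn–Siu type, except that a whole range of dimensions is paid for only once.

**Theorem 2.B.** *Let $L$ be a nef and big line bundle, and let $U\subseteq X\setminus\mathbf B_+(L)$ be open. Let $n=d_0\ge d_1\ge\dots\ge d_s=0$ be integers and let $c_1,\dots,c_s>0$. Assume that*
$$c_j\,(L^r\cdot W)^{1/r}\ge d_{j-1}\Big(1+\frac1r\Big)$$
*for every subvariety $W$ meeting $U$ whose dimension $r$ satisfies $d_j<r\le d_{j-1}$. If $m$ is an integer with $m>\sum c_j+\max c_j$, then $K_X+mL$ is globally generated on $U$ and separates the points of $U$.*

We first reduce both statements to a single cutting step, and then carry out this step in the two cases.

## 2.1 Preliminaries

Let $L$ be nef and big, and let $U\subseteq X\setminus\mathbf B_+(L)$ be open. We fix an ample $\mathbb Q$-divisor $A$ such that the stable base locus of $L-A$ is $\mathbf B_+(L)$. Then $L$ and $L-A$ have effective representatives missing any given point of $U$.

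We call $Z$ an *$\eta$-center* of $\Delta$ if $Z=X$, or if $Z$ is the center of a prime divisor $E$ over $X$ with $A_\Delta(E)\le\eta$.

**Definition 2.1.1.** A triple $(d,d',c)$, with $c\in\mathbb Q_{>0}$, is *admissible* if for every subvariety $Z$ with $d'<\dim Z\le d$ there is $\eta>0$ with the following property. Let $x\in Z\cap U$, and let $\Delta\geq0$ be a $\mathbb Q$-divisor which is klt at $x$ and has $Z$ as an $\eta$-center. Then there is an effective $\mathbb Q$-divisor $D\equiv cL$ such that $\Delta+D$ is lc at $x$ and has an lc center through $x$ of dimension at most $d'$.

The following bookkeeping is in the style of [1].

**Lemma 2.1.2.** *Let $n=d_0\ge\dots\ge d_s=0$, and assume that all the triples $(d_{j-1},d_j,c_j)$ are admissible. Let $N\equiv mL$ be a line bundle. If $m>\sum c_j$, then $K_X+N$ is globally generated on $U$. If $m>\sum c_j+\max c_j$, it separates the points of $U$.*

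*Proof.* Say that $(\Delta,Z)$ has *level $j$ at $x$* if $\Delta$ is lc at $x$, the subvariety $Z\ni x$ is either $X$ or an lc center, and $\dim Z\le d_j$. The pair $(0,X)$ has level $0$.

Suppose that $(\Delta,Z)$ has level $j-1$ but not level $j$. For small $\theta>0$, the divisor $(1-\theta)\Delta$ is klt at $x$ and has $Z$ as an $\eta/2$-center. By admissibility we reach level $j$ by adding a divisor of class $c_jL$. If $\Delta$ was not lc at some other point, this remains true. Iterating, we obtain $\Delta\equiv bL$ with $b\le\sum c_j$, which is lc at $x$ and has $\{x\}$ as an lc center.

Now let $x\ne y$ be points of $U$. Suppose that $(\Delta,Z)$ has level $j-1$ at both, and that $\dim Z>d_j$. We perform the step at $y$ and obtain $(\Delta',W)$. There are three cases.

1. If $\Delta'$ is not lc at $x$, we continue at $y$ alone.
2. If $\Delta'$ is lc at $x$ and $x\in W$, we have reached level $j$ at both points.
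3. If $\Delta'$ is lc at $x$ and $x\notin W$, we add a small multiple of an effective $\mathbb Q$-divisor of class $L$ which contains $W$ and misses $x$. Then we multiply by $1-\theta'$, with $\theta'$ very small. The result is not lc at $y$, is klt at $x$, and has $Z$ as an $\eta$-center. We repeat the $j$-th step at $x$ and continue at $x$ alone.

Level $s$ cannot hold at both points, so case 1 or case 3 eventually occurs. At most one step is repeated. After possibly exchanging the points, we obtain $\Delta\equiv bL$ with $b<m$, which is lc at $x$ with lc center $\{x\}$ and is not lc at $y$.

Finally, take $k\gg0$ divisible, a general $H\in|kA|$ through $x$, and an effective $P\equiv L-A$ missing $x$. For $0<\theta\ll\varepsilon\ll1$, put
$$\Delta''=(1-\theta)\Delta+\varepsilon(H/k+P).$$
The point $x$ is isolated in the zero scheme of $\mathcal J(\Delta'')$, and in the two-point case this scheme contains $y$. As $N-\Delta''$ is nef and big, Nadel vanishing ([12, Theorem 9.4.8]) gives $H^1(\mathcal O_X(K_X+N)\otimes\mathcal J(\Delta''))=0$. So there is a section which is nonzero at $x$ and vanishes on the rest of the zero scheme. □

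## 2.2 Proof of Theorem 2.A

By Lemma 2.1.2 it is enough to show that $(n,0,c)$ is admissible for every rational $c>e$. The subvariety $Z$ will play no role. Fix $x\in U$, a divisor $\Delta$ which is klt at $x$, and a rational number $c'$ with $e<c'<c$. Put $\nu=\sum\nu_j$, and choose $a_1$ such that $a_1L$ generates $1$-jets at $x$.

We will choose parameters $\varepsilon$, $q$, $l$, $k$, in this order. The constants $C,C_1,C_2$ below are independent of all four.

Given a rational $\varepsilon\in(0,1]$, we take a multiple $q$ of $a_1$ such that $q\varepsilon A$ and all the bundles
$$G_j:=q(L_j+\varepsilon A)$$
are very ample, and all the $G_j-K_X$ are ample. In Setting 1.2.1 we take
$$M=k\sum\nu_jG_j=kq(L+\varepsilon\nu A),\qquad\kappa=kq/c'.$$
Let $v$ be a minimizer and $W$ its center. For small $\varepsilon$, the class
$$cL-M/\kappa=(c-c'-c'\varepsilon\nu)L+c'\varepsilon\nu(L-A)$$
has an effective representative missing $x$. By Proposition 1.2.4, we only have to arrange that $W=\{x\}$.

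**Step 1:** *For $k\gg0$ we have $Q_v(M)\ge\kappa^n/C_1$.*

We argue as in [16]. The bundle $M$ generates jets of order $kq/a_1$ at $x$. By (d), a section with $v(s)>\kappa$ has multiplicity at $x$ greater than $\kappa/(C(1+A_\Delta(v)))$. Hence, after enlarging $C$, formula (1.2.1) gives
$$Q_v(M)\ge\frac{\kappa^n}{C\,(1+A_\Delta(v))^n}.$$
Comparison with the trivial valuation gives $F(v)\le\log h^0(M)\le n\log\kappa+C$. So $A_\Delta(v)-n\log(1+A_\Delta(v))$ is bounded above. Thus $A_\Delta(v)$ is bounded, and the assertion follows.

**Step 2:** *Let $P=M+\sum l_iG_i$, with $l_i\ge0$ and $\sum l_i\le nl$. For $k\gg0$ and every $j$,*
$$Q_v(P+G_j)\le\Big(1+\frac{1+C_2\varepsilon}{k}\Big)Q_v(P).\tag{2.2.1}$$

Put $a=k\nu_j-1$ and $P_0=P-aG_j$, so that $P_0-G_j$ is nef. Take $\nu_j+1$ general sections of $G_j$, and let $Y$ be their common zero locus. We regard
$$\mathcal M=\bigoplus_{b\ge0}H^0(P_0+bG_j)$$
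as a module over the polynomial ring on these sections.

By Kodaira vanishing, $P_0+bG_j$ has no higher cohomology for $b\ge0$. The Koszul complex then shows that $\mathcal M$ needs exactly $h^0(Y,P_0+bG_j)$ generators in each degree $b>\nu_j$.

If $\nu_j\ge n$, then $Y$ is empty. Otherwise, for $b\le a+1$ and $k\gg0$,
$$h^0(Y,P_0+bG_j)\le h^0(Y,P+G_j)\le2\,G_j^{\nu_j+1}\cdot M^{n-\nu_j-1}\le C\varepsilon\,q^nk^{n-\nu_j-1}.$$
The factor $\varepsilon$ appears because $L_j^{\nu_j+1}$ has zero intersection with every product of nef classes.

The same bounds on generators hold for the quotient of $\mathcal M$ by the submodule $\{v>\kappa t\}$. We apply Lemma 1.1.1 to this quotient, with $a_0=\nu_j$, and integrate against $e^{-t}dt$. We get
$$Q_v(P+G_j)\le\Big(1+\frac1{k-1}\Big)Q_v(P)+\frac{C\varepsilon\,\kappa^n}{k}.$$
Since the $G_i$ are globally generated, $Q_v(P)\ge Q_v(M)$. Step 1 now gives (2.2.1).

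**Step 3:** *The center is a point.*

Choose $\varepsilon$ small, with $1+C_2\varepsilon<c'/e$. Then choose $q$ as above, and $l$ such that
$$\frac{c'}e\,(l-n-q^nn!)>(1+C_2\varepsilon)\,l.\tag{2.2.2}$$

Suppose that $r=\dim W>0$. As $x\notin\mathbf B_+(L)$, we have $L^r\cdot W>0$. So there are integers $r_j\ge0$, with sum $r$, such that $L_1^{r_1}\cdots L_s^{r_s}\cdot W\ge1$. The very ample bundle $G=\sum r_jG_j$ satisfies
$$G^r\cdot W\ge q^r\,r!\prod_j\frac{r_j^{r_j}}{r_j!}\ge q^rr!.$$
We use Proposition 1.3.1 with $\delta=q^rr!$, and we apply (2.2.1) $lr$ times:
$$1+\frac re\cdot\frac{q\,(l-n-q^nn!)}{kq/c'+1/2}\le\frac{Q_v(M+lG)}{Q_v(M)}\le\Big(1+\frac{1+C_2\varepsilon}k\Big)^{lr}.$$
The two outer terms depend on $W$ only through $r\le n$. For $k\gg0$, their coefficients of $1/k$ contradict (2.2.2). Hence $W=\{x\}$. □

## 2.3 Proof of Theorem 2.B

We show that $(d_{j-1},d_j,c)$ is admissible for every rational $c>c_j$. Fix $Z$ of dimension $d$, with $d_j<d\le d_{j-1}$.

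Choose a rational $\theta>0$ with $(1-\theta)c>c_j$, and write $c((1-\theta)L+\theta A)=\tau H$ with $H$ very ample. The class $cL-\tau H$ has effective representatives missing any given point of $U$. So it suffices to find a divisor $D\equiv\tau H$ with the required properties.

For $1\le r\le d$, let $\delta_r$ be the least positive integer with $\tau\delta_r^{1/r}>d(1+1/r)$. By hypothesis $H^r\cdot W\ge\delta_r$ whenever $W$ meets $U$ and $d_j<r=\dim W\le d$. Fix $l$ such that
$$\frac r{r+1}\,\tau\delta_r^{1/r}(l-r-\delta_r)>dl\qquad(1\le r\le d).\tag{2.3.1}$$
For $k\gg0$ put
$$M=kH,\qquad\kappa=k/\tau,\qquad\eta^{-1}=k^2\kappa\,h^0(kH)\,h^0((k+l)H).$$
Let $x$ and $\Delta$ be as in Definition 2.1.1, and let $v$ be a minimizer, with center $W$.

*Claim:* We have $W\subseteq Z$ and
$$\frac{Q_v(M+lH)}{Q_v(M)}\le1+\frac{dl}k+O(k^{-2}),$$
where the implied constant depends only on $Z$, $H$ and $l$.

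Let us see how the Claim implies the theorem. If $r=\dim W>d_j$, we apply Proposition 1.3.1 with $G=H$ and $\delta=\delta_r$. By (2.3.1), this contradicts the Claim once $k$ exceeds a bound independent of $x$ and $\Delta$. So $\dim W\le d_j$, and Proposition 1.2.4 provides the divisor.

To prove the Claim, suppose first that $Z\ne X$. Let $E$ be a prime divisor with center $Z$ and $A_\Delta(E)\le\eta$. Any two filtrations have a common adapted basis. So we may choose a basis $(s_i)$ adapted to $v$ which contains a basis of $H^0(\mathcal I_Z(kH))$.

The divisor $D$ of Proposition 1.2.4 satisfies $\operatorname{ord}_ED\le\eta$, since $\Delta+D$ is lc at $x$. Hence $p_i\le\eta\kappa$ whenever $s_i$ vanishes on $Z$. As $\mathcal I_Z(kH)$ is globally generated and $Q_v(M)\le h^0(kH)$, we obtain
$$e^{-v(\mathcal I_Z)/\kappa}\,h^0((k+l)H)\le k^{-2}.\tag{2.3.2}$$
In particular $v(\mathcal I_Z)>0$, so $W\subseteq Z$. If $Z=X$, then (2.3.2) holds with $v(\mathcal I_Z)=\infty$.

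For $t<v(\mathcal I_Z)/\kappa$, the module $\bigoplus_bH^0(bH)/\{v>\kappa t\}$ is a quotient of $\bigoplus_bH^0(bH)/H^0(\mathcal I_Z(bH))$. The latter is a fixed finite module over a polynomial ring on $d+1$ sections of $H$. By Lemma 1.1.1, the Hilbert function of each of its quotients grows from degree $k$ to degree $k+l$ by a factor of at most $1+dl/k+O(k^{-2})$.

By (2.3.2), the remaining values of $t$ contribute at most $k^{-2}$ to the integral defining $Q_v(M+lH)$. Since $Q_v(M)\ge1$, the Claim follows. □

# CHAPTER 3. CUSP FORMS ON LOCALLY SYMMETRIC VARIETIES

Let $\mathcal D=G/K$ be a bounded symmetric domain of dimension $n$, where $G=\operatorname{Aut}(\mathcal D)^0$. Let $\Gamma\subset G$ be either a torsion free cocompact lattice or a neat arithmetic group, and put $U=\Gamma\backslash\mathcal D$.

We denote by $X$ a smooth projective toroidal compactification with simple normal crossing boundary $B$ ([2]). If $U$ is compact, then $X=U$ and $B=0$. We put $L=K_X+B$. The space of *cusp forms of weight $m$* is
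$$S_m(\Gamma)=H^0(X,K_X+(m-1)L).$$

**Theorem 3.A.** *The space $S_m(\Gamma)$ has no base point on $U$ and separates the points of $U$ in each of the following cases:*

*(a) $\mathcal D$ is a polydisc and $m\ge7$ (for the absence of base points, $m\ge4$ suffices);*

*(b) $\mathcal D$ is a product of discs and domains of type IV, and $m\ge12$;*

*(c) $\mathcal D$ is a ball and $m\ge11$.*

In classical terms, (a) concerns an arbitrary totally real field and an arbitrary neat level. Hilbert cusp forms of parallel weight $8$ have no common zero, and those of parallel weight $14$ separate orbits.

**Theorem 3.B.** *The same conclusion holds for every $\mathcal D$ if $m\ge15\log n+31$. If $\mathcal D$ is irreducible of rank $\rho$, it holds for $m\ge30\log\rho+52$.*

The geometric input is the following estimate. Unlike the volume bounds of [9] and [13], it involves neither the injectivity radius nor the systole.

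**Theorem 3.C.** *Every $r$-dimensional subvariety $W\subseteq X$ which meets $U$, with $r\geq1$, satisfies*
$$L^r\cdot W\ge r!/2^r.$$
*If $\mathcal D$ is of type $\mathrm I_{p,q}$, then $L^r\cdot W\ge\max\{r!,\,(p+q)^{r-1}\}$.*

A product of $r$ curves of genus two has degree $2^rr!$. So the first bound is optimal up to an exponential factor.

## 3.1 Background Material

### 3.1.1 Automorphic Bundles

A representation of $K$ defines a hermitian vector bundle on $U$, whose Chern forms come from invariant forms on $\mathcal D$. We use the following results of Mumford ([14, Theorems 1.4 and 3.1, Proposition 3.4]).

- Such a bundle has a canonical extension to $X$, on which the metric is good; in particular it has logarithmic growth.
- The Chern forms of a good metric, and their products, represent the corresponding classes of the extension.
- A multiple of $L$ is the pullback of an ample bundle on the Baily–Borel compactification.

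Thus $L$ is nef and big, and $\mathbf B_+(L)\subseteq B$. Goodness is preserved by pullback to a log resolution of a subvariety meeting $U$.

If an automorphic line bundle has semipositive curvature, then its extension is nef. Indeed the metric extends with plurisubharmonic weights having zero Lelong numbers, so [4] applies.

### 3.1.2 The Compact Dual

Invariant forms on $\mathcal D$ and on its compact dual $\check{\mathcal D}$ are both given by the $K$-invariant forms on the tangent space at the base point. Hence they form an algebra isomorphic to $H^*(\check{\mathcal D},\mathbb R)$. The curvatures on the two sides are opposite. So the Chern forms of a homogeneous bundle on $\mathcal D$ correspond to the Chern classes of the dual bundle on $\check{\mathcal D}$. This is Hirzebruch's proportionality principle.

The form corresponding to a Schubert class is strongly positive, a fact going back to Kostant. Indeed it is the average, over the compact group, of the current of integration on a Schubert variety.

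## 3.2 Degrees of Subvarieties

**Definition 3.2.1.** An invariant $(r,r)$-form $\tau$ is *integral* if there is a virtual representation $\xi$ of $K$ whose Chern character forms satisfy $\mathrm{ch}_j(\xi)=0$ for $j<r$ and $\mathrm{ch}_r(\xi)=\tau$.

Products of integral forms are integral. Let $\tau$ be integral, and let $W$ be an $r$-dimensional subvariety meeting $U$. Riemann–Roch on a log resolution $W'$ of $W$ gives
$$\int_{W\cap U}\tau=\chi(W',\xi)\in\mathbb Z.\tag{3.2.1}$$

The tautological bundles need not descend to $U$, since $\Gamma$ need not lift to the matrix group. The next lemma shows that this costs only one denominator, whatever the degree.

**Lemma 3.2.2.** *Let $\widetilde G\to G$ be the covering of $G$ by one of the groups $SU(p,q)$, $SO^*(2g)$, $Sp(2g,\mathbb R)$. Let $h$ be the dimension of its standard representation $V$, and let $E$ be a $\widetilde G$-homogeneous bundle on $\mathcal D$. If $P$ is a weighted homogeneous polynomial with integer coefficients, then $h\,P(c_1(E),c_2(E),\dots)$ is integral.*

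*Proof.* For the $\gamma$-operations, the Chern character of $\gamma^j(E-\operatorname{rk}E)$ is $c_j(E)$ plus terms of higher degree. Substituting these elements in $P$, we get a virtual homogeneous bundle $\xi$ whose Chern character begins with $P(c(E))$.

The center of $\widetilde G$ is cyclic and acts on $V$ through a faithful character $\chi$. Write $\xi=\sum_{j\geq1}\xi_j$, a finite sum, where the center acts on $\xi_j$ through $\chi^{-j}$.

The Adams operation $\psi^jV$ is a virtual representation of $\widetilde G$ of dimension $h$ and central character $\chi^j$. It gives a trivial virtual bundle on $\check{\mathcal D}$, so its Chern character form is the constant $h$. Therefore $\sum\xi_j\otimes\psi^jV$ is a virtual representation of $K$ with Chern character $h\,\mathrm{ch}(\xi)$. □

**Proposition 3.2.3.** *For $0\le r\le n$ we can write $c_1(L)^r=\sum a_i\tau_i$, where the forms $\tau_i$ are integral and strongly positive and $a_i\ge r!/2^r$. In type $\mathrm I_{p,q}$, for $r\geq1$, we can take $a_i\ge\max\{r!,(p+q)^{r-1}\}$.*

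*Proof.* By the multinomial formula, the first assertion passes to products. So we assume that $\mathcal D$ is irreducible. That assertion is clear for $r\le1$, because $c_1(L)$ is integral.

*Type $\mathrm I_{p,q}$.* Here $h=p+q$, and $c_1(L)=h\,c_1(E)$ for a tautological bundle $E$. The Schubert classes $\sigma_\lambda$ are integer polynomials in the $c_j(E)$. Pieri's rule gives
$$c_1(L)^r=\sum_\lambda h^{r-1}f^\lambda\cdot(h\sigma_\lambda).$$
The sum runs over the partitions of $r$ inside the $p\times q$ rectangle, and $f^\lambda\ge1$ is the number of standard tableaux. The forms $h\sigma_\lambda$ are integral by Lemma 3.2.2. All hook lengths are at most $h$, and one of them equals $1$. So the hook formula gives $h^{r-1}f^\lambda\ge r!$.

*Types $\mathrm{II}_g$ and $\mathrm{III}_g$.* Here $h=2g$ and $c_1(L)=\iota\,c_1(E)$, where $E$ is tautological of rank $g$, and $\iota=g-1$ or $\iota=g+1$ respectively. In both cases $\iota\ge g/2$.

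The Schur $Q$-polynomials $Q_\lambda(E)$ are integer polynomials in the $c_j(E)$, and they are positive multiples of the Schubert classes ([17, §6]). They are indexed by strict partitions with parts at most $g-1$, respectively $g$; in particular all parts are at most $\iota$. Denoting by $\ell(\lambda)$ the number of parts, we have
$$c_1(L)^r=\sum_{|\lambda|=r}\frac{(2\iota)^r\,g^\lambda}{2^{\ell(\lambda)}\,2g}\cdot\big(2g\,Q_\lambda(E)\big).$$
Here $g^\lambda$ is the number of shifted standard tableaux. It equals $r!/\Pi_\lambda$, where $\Pi_\lambda$ is the product of the shifted hook lengths ([18]).

Every hook length is at most $2\iota$. The $b$-th row contains the hook length $\lambda_b\le\iota$, and the last row contains the hook length $1$. Hence $2^{\ell(\lambda)}\Pi_\lambda\le2(2\iota)^{r-1}$. So each coefficient is at least $r!\,\iota/(2g)\ge r!/4$, which suffices for $r\ge2$.

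*The remaining types.* Let $H$ correspond to the ample generator of $\operatorname{Pic}\check{\mathcal D}$.

- In type $\mathrm{IV}_n$ we have $L=nH$, and $2H$ comes from a character of $K$.
- For the exceptional domain of dimension $16$ we have $L=12H$, and $3H$ comes from a character of $K$.
- For the exceptional domain of dimension $27$ we have $L=18H$, and $2H$ comes from a character of $K$.

So $c_1(L)^r=a^r\tau$, with $\tau$ integral and strongly positive, and $a=n/2,\ 4,\ 9$ respectively. In each case $2a\ge(n!)^{1/n}\ge(r!)^{1/r}$. □

*Proof of Theorem 3.C.* We have $0<L^r\cdot W=\sum a_i\int_{W\cap U}\tau_i$. By positivity and (3.2.1), the integrals are non-negative integers. So one of them is at least $1$, and $L^r\cdot W\ge\min a_i$. □

## 3.3 Proof of Theorems 3.A and 3.B

**Step 1:** *Products of discs and domains of type IV.*

For a polydisc, $L=\sum L_j$, where $L_j$ extends the canonical bundle of the $j$-th factor. By §3.1.1 each $L_j$ is nef. The square of its Chern form vanishes, so we may take $\nu_j=1$. Theorem 2.A gives generation for $m-1>e$ and separation for $m-1>2e$. This proves Theorem 3.A(a).

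For (b), we attach to a factor of type $\mathrm{IV}_{n_j}$ the bundle $L_j=2H$, with $\nu_j=n_j$. To a disc we attach twice its canonical bundle, with $\nu_j=1$. Then $\sum\nu_jL_j\equiv2L$. So it suffices that $(m-1)/2>2e$, which holds for $m\ge12$.

**Step 2:** *Arbitrary domains.*

Theorem 3.C gives $(L^r\cdot W)^{1/r}\ge(r+1)/(2e)$. We apply Theorem 2.B with $d_j=\lfloor d_{j-1}/e\rfloor$. If $r>d_j$ then $r>d_{j-1}/e$, so we may take $c_j=2e^2$. At most $\log n+1$ steps are needed. Hence it suffices that
$$m-1>2e^2(\log n+2).$$
Since $2e^2<15$, this holds for $m\ge15\log n+31$.

**Step 3:** *Domains of type $\mathrm I_{p,q}$, with $p\le q$.*

Put $h=p+q$. As in Step 2, but using $L^r\cdot W\ge r!$, we perform $\lceil\log p\rceil$ steps of cost $e^2$. They lower the dimension from $pq$ to some $d\le h$. Then we use $(L^r\cdot W)^{1/r}\ge h^{1-1/r}$ in three more steps.

- We go from $d$ to $d'=\min\{d,\lfloor\log_2h\rfloor\}$ at cost $3$. In this range $r\ge2$ and $h^{1-1/r}\ge h/2$.
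- We go from $d'$ to $\min\{d',1\}$ at cost $8/5$. In this range $r\ge2$, and $\frac85\sqrt h\ge\frac32\log_2h$ for all $h$.
- We go to $0$ at cost $2$, because $L\cdot W\ge1$ for curves.

For a ball $p=1$, and only these three steps occur. The condition of Theorem 2.B becomes $m-1>6.6+3$, which proves Theorem 3.A(c). For general $p$ it suffices that $m-1>e^2(\log p+2)+6.6$, and this holds for $m\ge8\log p+23$.

**Step 4:** *Irreducible domains.*

Types I and IV are covered by Steps 3 and 1. Every other irreducible domain of rank $\rho$ has $n\le4\rho^2$. For these domains Step 2 applies as soon as $m\ge30\log\rho+52$. □

## 3.4 Final Remarks

Theorem 2.B also applies outside the locally symmetric setting.

**Corollary 3.4.1.** *If $\Omega^1_X$ is ample, then $|mK_X|$ defines an injective morphism for every $m\ge14\sqrt n+1$.*

*Proof.* By Fulton–Lazarsfeld ([6]), for every partition $\lambda$ of $r\le n$ the Schur class $s_\lambda(\Omega_X^1)$ has positive degree on every $r$-dimensional subvariety $W$. Hence
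$$K_X^r\cdot W=\sum_{|\lambda|=r}f^\lambda\,s_\lambda(\Omega^1_X)\cdot W\ge\sum f^\lambda\ge\sqrt{r!}.$$
So in Theorem 2.B we may take $d_j=\lfloor d_{j-1}/4\rfloor$ and $c_j=2\sqrt{2e\,d_{j-1}}$. Then $\sum c_j+\max c_j\le6\sqrt{2en}<14\sqrt n$. □

Two questions remain open. First, our morphisms are injective, but we do not prove that they separate tangent vectors. Second, we do not know whether the logarithm in Theorem 3.B is necessary. It counts the cutting steps. For polydiscs Theorem 2.A replaces all of them by a single one, but this uses the many nef automorphic line bundles of a product, which an irreducible domain does not have.
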